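\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title{ProxTrim: An Accelerated Width-Independent Parallel Framework\\
for Positive Linear and Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that solves packing and covering linear programs with $N$ nonzero entries to relative accuracy $\eps$ in $O(\eps^{-1}\log^2(N/\eps))$ parallel rounds of nearly linear work. The bound does not depend on the size of the entries. Earlier parallel solvers with this property need $\Ot(\eps^{-2})$ rounds, and the rate $\eps^{-1}$ had been reached only by sequential or width-dependent methods. As in ProxSARAH \cite{PNPT}, each iteration combines a long proximal step with a short averaging step. We add a trimming procedure that keeps the proximal iterate feasible up to a constant factor at no cost in accuracy. The same analysis solves positive semidefinite programs in $\Ot(\eps^{-1})$ iterations. It tolerates Gaussian sketches of any rank, including rank one, which lowers the total work for these programs from $\Ot(N\eps^{-9/2})$ to $\Ot(N\eps^{-5/2})$. For linear programs we also give a message-passing variant whose number of rounds is optimal up to logarithmic factors.
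\end{abstract}

\noindent\textbf{Keywords:} Packing and covering; positive semidefinite programming; width-independence; parallel algorithms; acceleration; averaging step.

\section{Introduction}\label{sec:intro}
We study the following pair of packing and covering problems:
\begin{equation}\label{eq:sdp}
\max_{x\in\R^d_+}\Big\{\one^\top x:\ \A(x):=\sum_{i=1}^dx_iA_i\preceq I\Big\},
\qquad
\min_{Y\succeq0}\Big\{\tr Y:\ \ip{A_i,Y}\ge1,\ i=1,\dots,d\Big\},
\end{equation}
where $A_1,\dots,A_d$ are nonzero positive semidefinite $n\times n$ matrices. This pair is called a positive semidefinite program (SDP).

If each $A_i$ is diagonal, with the $i$-th column of a matrix $M\in\R_+^{n\times d}$ on its diagonal, then \eqref{eq:sdp} becomes a positive linear program (LP):
\begin{equation}\label{eq:lp}
\max_{x\in\R^d_+}\big\{\one^\top x:\ Mx\le\one\big\},
\qquad
\min_{y\in\R^n_+}\big\{\one^\top y:\ M^\top y\ge\one\big\}.
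\end{equation}
Rescaling rows and columns brings any positive objective and right-hand side to this form. We write $N$ for the number of nonzero entries in the input plus $n+d$. The notation $\Ot$ hides powers of $\log(N/\eps)$.

\paragraph{Motivation:}
Problem \eqref{eq:lp} includes fractional set cover, fractional matching in hypergraphs, bandwidth allocation, and zero-sum games with nonnegative payoffs. Problem \eqref{eq:sdp} is a subroutine in spectral sparsification and robust estimation. The iteration count of a general first-order method on these problems grows polynomially with a \emph{width} parameter, such as the optimal value times $\max_i\|A_i\|$. A solver is \emph{width-independent} if it avoids this dependence. It is \emph{parallel} if its depth is polylogarithmic in $N$ for fixed $\eps$.

For about a decade there has been a gap between two kinds of width-independent solvers for \eqref{eq:lp}. Sequential solvers attain the accelerated rate $\eps^{-1}$, while parallel solvers attain $\eps^{-2}$. To our knowledge it has remained open whether one method can be accelerated, parallel and width-independent. We show that it can.

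A second question concerns \eqref{eq:sdp}. The existing nearly linear-time solvers approximate a matrix exponential in every iteration by a sketch of rank $\Ot(\eps^{-2})$. Carmon, Duchi, Sidford and Tian \cite[Section 5]{CDST} left open whether a rank-one sketch can be used instead. Our framework answers this question too.

\paragraph{Related work:}
Luby and Nisan \cite{LN} gave the first width-independent parallel solver for \eqref{eq:lp}, with $\Ot(\eps^{-4})$ rounds. Their method was carried over to distributed models \cite{BBR,KMW} and to mixed constraints \cite{Young}. Allen-Zhu and Orecchia \cite{AOa} obtained $\Ot(\eps^{-3})$ rounds by minimizing an exponential penalty, which we also use. Mahoney, Rao, Wang and Zhang \cite{MRWZ} obtained $\Ot(\eps^{-2})$ rounds; see also \cite{DO}.

Accelerated coordinate descent solves packing LPs \cite{AOb} and covering LPs \cite{WRM} in time $\Ot(N/\eps)$, but it updates one coordinate at a time. Smoothing \cite{Nesterov} and area convexity \cite{Sherman,BSW} give parallel methods with rate $\eps^{-1}$ and a polynomial dependence on a width. For special problems such as bipartite matching, this dependence can be avoided \cite{AJJST}.

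For \eqref{eq:sdp}, the first width-independent parallel solver is due to Jain and Yao \cite{JY}. The number of iterations was reduced to $\Ot(\eps^{-3})$ in \cite{ALO,PTZ} and to $\Ot(\eps^{-2})$ in \cite{JLT}. Sketching the exponential goes back to Arora and Kale \cite{AK}. The rank-one sketch of \cite{CDST} gives work proportional to $\eps^{-5/2}$, with a polynomial dependence on the width.

\paragraph{Our approach and contribution:}
Our averaging step draws in part on the ProxSARAH scheme of Pham, Nguyen, Phan and Tran-Dinh \cite{PNPT} for nonconvex stochastic optimization. That scheme takes a proximal step of constant length and then moves only a small fraction of the way toward the result. Stability depends on the product of the two step-sizes, so the proximal step can stay long. We use a similar separation. Our increasing step-sizes and the trade-off between epoch length and batch size also have analogues there. We do not need the SARAH estimator itself.

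The exponential penalty for \eqref{eq:sdp} is smooth only along moves that change $\A(x)$ by about $\eps$. Earlier parallel solvers respect this limit by changing each coordinate by a factor of at most $1\pm\eps$. We let a proximal iterate $z$ change by constant factors, and we average it into the main iterate with a weight of about $\eps$. This is safe as long as $\A(z)\preceq O(1)I$.

An exact projection onto that constraint would itself be an optimization over the packing constraints. Our main new ingredient replaces it with a crude \emph{trimming} procedure. Trimming shrinks $z$ and returns a dual matrix that accounts for the shrinkage. The trace of this matrix is at most the mass removed from $z$, so trimming adds no error to the duality gap. The three-sequence form of our iteration comes from accelerated methods \cite{AT,Lan}, and its use for packing problems comes from \cite{AOb}.

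We obtain three results.
\begin{itemize}
\item[(a)] \textbf{Parallel acceleration:} Problems \eqref{eq:sdp} and \eqref{eq:lp} are solved deterministically in $O(\eps^{-1}\log^2(nd/\eps))$ rounds. The output contains both a packing and a covering solution. For LPs, the work is $\Ot(N/\eps)$ and the depth is $\Ot(1/\eps)$.
\item[(b)] \textbf{Single sample and mini-batch sketches:} For any $1\le b\le1/\eps$, problem \eqref{eq:sdp} is solved in $\Ot(1/(b\eps^2))$ iterations with gradients sketched at rank $b$. The total work is $\Ot(N\eps^{-5/2})$.
\item[(c)] \textbf{Nearly optimal distributed complexity:} Problem \eqref{eq:lp} is solved in $\Ot(1/\eps)$ rounds of local communication, with one number per message. Every algorithm in this model needs $\Omega(1/\eps)$ rounds.
\end{itemize}

\paragraph{Comparison:}
Table~\ref{tbl} lists the best earlier bounds that we know. For LPs, we match the work of the sequential solvers and improve the parallel ones by a factor $1/\eps$ in both work and depth. For SDPs, we save a factor $1/\eps$ in iterations and $1/\eps^2$ in work.

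\begin{table}[ht]
\centering\small
\begin{tabular}{llccc}
\toprule
Problem & Algorithm & Iterations & Sketch rank & Work\\
\midrule
LP & Luby and Nisan \cite{LN} & $\eps^{-4}$ & -- & $N\eps^{-4}$\\
 & Allen-Zhu and Orecchia \cite{AOa} & $\eps^{-3}$ & -- & $N\eps^{-3}$\\
 & Mahoney et al.\ \cite{MRWZ} & $\eps^{-2}$ & -- & $N\eps^{-2}$\\
 & Coordinate descent \cite{AOb,WRM} & sequential & -- & $N\eps^{-1}$\\
 & Area convexity \cite{BSW} & $\text{width}\cdot\eps^{-1}$ & -- & $\text{width}\cdot N\eps^{-1}$\\
 & \textbf{ProxTrim} & $\eps^{-1}$ & -- & $N\eps^{-1}$\\
\midrule
SDP & Allen-Zhu et al.\ \cite{ALO}, Peng et al.\ \cite{PTZ} & $\eps^{-3}$ & $\eps^{-2}$ & $N\eps^{-11/2}$\\
 & Jambulapati, Li and Tian \cite{JLT} & $\eps^{-2}$ & $\eps^{-2}$ & $N\eps^{-9/2}$\\
 & \textbf{ProxTrim}, mini-batch & $\eps^{-1}$ & $\eps^{-1}$ & $N\eps^{-5/2}$\\
 & \textbf{ProxTrim}, single sample & $\eps^{-2}$ & $1$ & $N\eps^{-5/2}$\\
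\bottomrule
\end{tabular}
\caption{Complexity up to logarithmic factors. We charge every SDP solver $\Ot(N\eps^{-1/2})$ per sketch vector, even where the original paper states a larger cost.}\label{tbl}
\end{table}

\paragraph{Paper organization:}
Section~\ref{sec:tools} introduces the penalty and the gradient estimators. Section~\ref{sec:alg} states the algorithm and its guarantees. Section~\ref{sec:dist} treats the distributed model. The main proofs are in the appendices.

\section{Mathematical tools and preliminaries}\label{sec:tools}
We first fix notation and a normalization. We then describe the penalty function and the estimators of its gradient.

\subsection{Notation and standard facts}
For symmetric matrices, $\ip{X,Y}:=\tr(XY)$ and $\|X\|$ is the spectral norm. For vectors, $\circ$ is the entrywise product and inequalities are entrywise. Work and depth are measured in exact real arithmetic, where a scalar exponential or a Gaussian sample has unit cost.

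The function $X\mapsto\tr e^X$ is convex and monotone with respect to $\preceq$, and its gradient is $e^X$. The Golden--Thompson inequality states that $\tr e^{X+D}\le\tr(e^Xe^D)$ for symmetric $X$ and $D$ \cite{Bhatia}.

\subsection{Normalization and approximate optimality}
Multiplying all $A_i$ by one scalar enforces the following condition, which we assume throughout.

\begin{assumption}[Scaling]\label{as:scale}
We have $\min_i\tr A_i=1$.
\end{assumption}

Let $\OPT$ be the value of the packing problem. Every feasible pair $(x,Y)$ satisfies $\one^\top x\le\ip{\A(x),Y}\le\tr Y$. The matrix $Y=I$ is feasible, and so is the coordinate vector of an index with $\tr A_i=1$. Hence $1\le\OPT\le n$.

We call $(x,Y)$ an \emph{$\eps$-solution} if both are feasible and $\one^\top x\ge(1-\eps)\tr Y$. Both are then optimal up to a factor $1-\eps$.

\subsection{The exponential penalty}
Fix $\eps\in(0,1/101]$ and define
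\begin{equation}\label{eq:F}
L:=\ln\frac{14nd}{\eps},\qquad\mu:=\frac{\eps}{L},\qquad
Y(x):=\exp\Big(\frac{\A(x)-I}{\mu}\Big),\qquad F(x):=\mu\tr Y(x)-\one^\top x.
\end{equation}
The function $F$ is convex, and $\nabla_iF(x)=\ip{A_i,Y(x)}-1$. Parts (a) and (b) of the next lemma are variants of facts in \cite{AOa,ALO}. Part (c) measures a step against an auxiliary vector $z$, which need not be comparable to $x$.

\begin{lemma}\label{le:F}
Let $x\ge0$ and $a_i:=\ip{A_i,Y(x)}$.
\begin{itemize}
\item[(a)] We have $F(x)\ge-(1+\eps)\OPT$. If $F(x)\le0$, then $\A(x)\preceq(1+2\eps)I$.
\item[(b)] We have $F(x)-\ip{\nabla F(x),x}\le-(1-2\eps)\tr Y(x)+\eps$.
\item[(c)] Let $z\ge0$ satisfy $\A(z)\preceq KI$. For $\delta\in[-1,1]^d$ and $0\le\theta\le\mu/K$,
\[
F(x-\theta\,z\circ\delta)\le F(x)-\theta\sum_iz_i(a_i-1)\delta_i+\frac{\theta^2K}{\mu}\sum_iz_ia_i\delta_i^2.
\]
\end{itemize}
\end{lemma}

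\subsection{Gradient estimators and their basic property}
One assumption covers both exact and sketched gradients.

\begin{assumption}[Relative variance]\label{as:est}
There is a known $\sigma^2\in[0,2]$ such that, given $x$ and conditionally on the past, the estimator $\widehat Y\succeq0$ and its mean $\widetilde Y$ satisfy
\[
\|\widetilde Y-Y(x)\|\le\nu:=\frac{\eps}{120n},
\qquad
\mathrm{Var}\,\ip{A_i,\widehat Y}\le\sigma^2\ip{A_i,\widetilde Y}^2\quad\text{for all }i.
\]
\end{assumption}

\paragraph{Exact estimator:} The choice $\widehat Y=Y(x)$ has $\sigma=0$.

\paragraph{Sketched estimator:} Let $B$ be symmetric with $\|B^2-Y(x)\|\le\nu$, and let $G\in\R^{n\times b}$ have independent standard Gaussian entries. Put
\begin{equation}\label{eq:sketch}
\widehat Y:=\tfrac1bBGG^\top B.
\end{equation}
Then $\widetilde Y=B^2$ and $\mathrm{Var}\,\ip{A_i,\widehat Y}=\frac2b\tr\big((BA_iB)^2\big)\le\frac2b\ip{A_i,B^2}^2$. So we may take $\sigma^2=2/b$.

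\medskip
The following scalar inequality controls one coordinate of a step. It holds for arbitrarily large gradients, which is why we never truncate them. Lemmas~\ref{le:F} and~\ref{le:scalar} are proved in Appendix~\ref{app:A}.

\begin{lemma}\label{le:scalar}
Let $0<\eta\le1/2$, and let $U\ge0$ be a random variable with mean $u$ and variance at most $\sigma^2u^2$. Put $\xi:=U-\eta$, $\bar\xi:=u-\eta$ and $\delta:=\xi/(1+\xi)$. Then $|\delta|\le1$ and
\[
\E\Big[\bar\xi-\delta-2(1+\sigma^2)\bar\xi\delta+\tfrac14u\delta^2\Big]\le6\eta\sigma^2u.
\]
\end{lemma}

\section{The ProxTrim framework and its convergence}\label{sec:alg}
A \emph{valid trimming} is a procedure that takes $z>0$ with $\A(z)\preceq14I$ and returns a vector $z'$ and a matrix $\Lambda\succeq0$ such that
\begin{itemize}
\item[(T1)] $\A(z')\preceq7I$;
\item[(T2)] $z_ie^{-\ip{A_i,\Lambda}}\le z_i'\le z_i$ for all $i$;
\item[(T3)] $\tr\Lambda\le\one^\top z-\one^\top z'$.
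\end{itemize}
Choose an integer epoch length $m\ge\max\{1,42\sigma^2/\eps\}$ and set
\begin{equation}\label{eq:param}
\begin{gathered}
c:=2(1+\sigma^2),\qquad\gamma:=\frac{\mu}{2016\,m},\qquad
S:=\Big\lceil\frac{\ln(1/\eps)}{m\gamma}\Big\rceil,\qquad T:=Sm,\\
\eta_t:=\frac{(1-\gamma)^{T-1-t}}{2m},\qquad\Gamma:=\frac1{2m\gamma}=\frac{1008L}{\eps}.
\end{gathered}
\end{equation}
The number of epochs is $S=O(\eps^{-1}L\ln(1/\eps))$ for every $m$.

\begin{algorithm}[ht]
\caption{(ProxTrim)}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Initialization:} Set $z_{0,i}:=1/(2d\tr A_i)$ for all $i$, and $w_0:=z_0$.
\For{$s=1,\dots,S$}
\For{$t=(s-1)m,\dots,sm-1$}
\State Set $x_t:=(1-\gamma)w_t+\gamma z_t$ and draw an estimator $\widehat Y_t$ of $Y(x_t)$.
\State \textbf{Proximal step:} $\hat z_{t+1,i}:=z_{t,i}/(1+\eta_tv_{t,i})$, where $v_{t,i}:=\ip{A_i,\widehat Y_t}-1$.
\State \textbf{Averaging step:} $w_{t+1}:=(1-\gamma)w_t+\gamma\big[z_t+c(\hat z_{t+1}-z_t)\big]$.
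\State If $t+1<sm$, set $z_{t+1}:=\hat z_{t+1}$.
\EndFor
\State \textbf{Trimming:} Apply a valid trimming to $\hat z_{sm}$ to get $(z_{sm},\Lambda_s)$.
\EndFor
\State Set $Z:=\Gamma^{-1}\big(\sum_{t<T}\eta_t\widehat Y_t+\sum_{s\le S}\Lambda_s\big)$.
\State \textbf{Output:} $\bar x:=w_T/(1+2\eps)$ and $\bar Y:=Z/(1-2\eps)$.
\end{algorithmic}
\end{algorithm}

The vector $\hat z_{t+1}$ minimizes $\eta_t\ip{v_t,y}+\sum_i(y_i-z_{t,i}\ln y_i)$ over $y>0$. This is the multiplicative proximal step of Eggermont \cite{Eggermont}. With exact gradients we take $m=1$. The proximal step-size $\eta_t$ then increases to $1/2$, while the averaging step-size $\gamma$ stays of order $\eps/L$.

\subsection{The inner loop: Key estimate}
Let $\E_t$ denote expectation conditioned on everything that precedes the draw of $\widehat Y_t$. The next lemma is proved in Appendix~\ref{app:key}.

\begin{lemma}\label{le:key}
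Under Assumption~\ref{as:est}, the iterates of Algorithm~\ref{alg:main} satisfy
\begin{equation}\label{eq:inv}
\A(z_t)\preceq14I,\qquad\A(\hat z_{t+1})\preceq14I,\qquad w_t\ge c\gamma z_t>0.
\end{equation}
Moreover, for $0\le t<T$,
\begin{equation}\label{eq:key}
\E_t\Big[\frac{\eta_t}{\gamma}F(w_{t+1})+\one^\top\hat z_{t+1}+(1-3\eps)\eta_t\tr\widehat Y_t\Big]
\le\frac{\eta_{t-1}}{\gamma}F(w_t)+\one^\top z_t+2\eps\eta_t.
\end{equation}
\end{lemma}

In \eqref{eq:key}, the mass $\one^\top z$ acts as a budget from which the trace of the dual solution is paid. Property (T3) lets trimming draw on the same budget.

\subsection{The outer loop: Trimming}
Let $P(z):=e^{L\A(z)}/\tr e^{L\A(z)}$. A \emph{rough estimate} of $P(z)$ is a matrix $\widehat P\succeq0$ of trace one with
\begin{equation}\label{eq:rough}
\tfrac12\ip{A_i,P(z)}\le\ip{A_i,\widehat P}\le2\ip{A_i,P(z)}\qquad\text{for all }i.
\end{equation}

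\begin{algorithm}[ht]
\caption{(Trimming)}\label{alg:trim}
\begin{algorithmic}[1]
\State \textbf{Input:} $z>0$ with $\A(z)\preceq14I$. Set $\Lambda:=0$ and $\beta:=1/(14L)$.
\Loop
\State Compute a rough estimate $\widehat P$ of $P(z)$, and set $p_i:=\ip{A_i,\widehat P}$.
\State If $\sum_iz_ip_i\le3$, \textbf{return} $(z,\Lambda)$.
\State Find $\tau>0$ with $\sum_iz_i\min\{p_i,\tau\}=2$.
\State Set $z_i\gets z_i/(1+\beta\min\{p_i/\tau,1\})$ for all $i$, and $\Lambda\gets\Lambda+(\beta/\tau)\widehat P$.
\EndLoop
\end{algorithmic}
\end{algorithm}

The threshold $\tau$ is large enough that the removed mass pays for the increase of $\Lambda$. It is small enough that the coordinates shrunk at the full rate $\beta$ carry a constant part of the load $\sum_iz_ip_i$. It can be found by sorting the $p_i$ and taking prefix sums. The next lemma is proved in Appendix~\ref{app:trim}.

\begin{lemma}\label{le:trim}
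Algorithm~\ref{alg:trim} is a valid trimming. Over a whole run of Algorithm~\ref{alg:main}, it makes $O(L^2/\eps)$ passes through its loop.
\end{lemma}

\subsection{Convergence analysis}
Lemma~\ref{le:key} leads to the following guarantee, proved in Appendix~\ref{app:main}.

\begin{theorem}\label{th:main}
Run Algorithm~\ref{alg:main} with the parameters \eqref{eq:param}, an estimator satisfying Assumption~\ref{as:est}, and any valid trimming. Then $\bar Y$ is always feasible, and
\begin{equation}\label{eq:gap}
\E\big[F(w_T)+(1-3\eps)\tr Z\big]\le4\eps.
\end{equation}
The output $(\bar x,\bar Y)$ is a $101\eps$-solution with probability at least $9/10$. In particular, it is always such a solution if the estimator and the trimming are deterministic.
\end{theorem}

Our main result is the case of exact gradients.

\begin{theorem}\label{th:parallel}
Let $\eps\in(0,1/2]$.
\begin{itemize}
\item[(a)] An $\eps$-solution of \eqref{eq:lp} can be computed deterministically in $O(\eps^{-1}\log^2(nd/\eps))$ rounds. A round consists of one product with $M$, one product with $M^\top$, at most one sort, and a constant number of entrywise operations and prefix sums. The depth is $O(\eps^{-1}\log^3(N/\eps))$ and the work is $O(N\eps^{-1}\log^3(N/\eps))$.
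\item[(b)] An $\eps$-solution of \eqref{eq:sdp} can be computed deterministically in the same number of rounds. Here the two products are replaced by one evaluation of $\A$, one matrix exponential, and its inner products with the $A_i$.
\end{itemize}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:main} at accuracy $\eps/101$ with $\widehat Y_t=Y(x_t)$, $\sigma=0$ and $m=1$. Trim by Algorithm~\ref{alg:trim} with $\widehat P=P(z)$. There are $S=O(L^2/\eps)$ inner iterations, and $O(L^2/\eps)$ trimming passes by Lemma~\ref{le:trim}. Each is one round. For \eqref{eq:lp} all matrices are diagonal, so a round takes $O(N\log N)$ work and $O(\log N)$ depth.
\end{proof}

\subsection{Trade-off between sketch rank and step-sizes}
For the sketch \eqref{eq:sketch}, the condition on the epoch length becomes $mb\ge84/\eps$. Both step-sizes scale as $1/m$. A smaller rank therefore means shorter steps and longer epochs, and the number of sketch vectors per epoch stays of order $1/\eps$. The next theorem is proved in Appendix~\ref{app:sketch}.

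\begin{theorem}\label{th:sketch}
Let $\eps\in(0,1/2]$, and let $b$ be an integer with $1\le b\le1/\eps$. With probability at least $2/3$, Algorithm~\ref{alg:main} computes an $\eps$-solution of \eqref{eq:sdp} in $\Ot(1/(b\eps^2))$ inner iterations, each using one sketch of rank $b$. The total work is $\Ot(N\eps^{-5/2})$ and the depth is $\Ot(\eps^{-5/2}/b)$. The covering solution is returned as a sum of $\Ot(\eps^{-2})$ matrices of rank one.
\end{theorem}

The choice $b=1$ gives a width-independent solver driven by a rank-one sketch, as sought in \cite{CDST}. Its trimming passes use sketches of logarithmic rank, but they contribute only $\Ot(N/\eps)$ work in total. The choice $b=\lfloor1/\eps\rfloor$ gives depth $\Ot(\eps^{-3/2})$ with the same work bound.

\begin{remark}
The constants in \eqref{eq:param} were chosen to keep the proofs short. Our results are theoretical, and we report no experiments.
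\end{remark}

\section{A distributed method for linear programs}\label{sec:dist}
Consider the bipartite network with one node for each variable of the packing problem in \eqref{eq:lp}, one node for each constraint, and one edge for each nonzero entry of $M$ \cite{BBR,KMW}. The instance satisfies Assumption~\ref{as:scale}. Each node knows $n$, $d$, $\eps$ and its own entries. In a round, it may send one real number to each neighbor. At the end, it outputs its coordinate of $x$ or $y$. With messages of unbounded size, $\Ot(1/\eps)$ rounds are known to suffice \cite{KMW}. With one number per message, the best earlier bound that we know is $\Ot(\eps^{-2})$ \cite{MRWZ,DO}.

The inner loop of Algorithm~\ref{alg:main} is already local. Algorithm~\ref{alg:trim} is not, because it uses global sums. We replace it with the following rule, which is in the spirit of the parallel greedy method of \cite{LN}. Start from $\Lambda=0$. For $r=0,\dots,R-1$, where $R:=\lceil\log_2(20n^2/\eps)\rceil$, perform
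\begin{equation}\label{eq:local}
\begin{gathered}
h_r:=\frac{2^r\eps}{2n},\qquad V_r:=\{j:(Mz)_j>7\},\qquad k_{r,i}:=\sum_{j\in V_r}M_{ji},\\
z_i\gets\frac{z_i}{1+h_rk_{r,i}}\ \ \text{for all }i,\qquad
\Lambda_{jj}\gets\Lambda_{jj}+h_r\ \ \text{for }j\in V_r.
\end{gathered}
\end{equation}

\begin{theorem}\label{th:dist}
If all column sums of $M$ are at most $n/\eps$, then \eqref{eq:local} is a valid trimming. For every instance of \eqref{eq:lp} and every $\eps\in(0,1/2]$, a deterministic distributed algorithm computes an $\eps$-solution in $O(\eps^{-1}\log^2(nd/\eps)\log(1/\eps))$ rounds.
\end{theorem}

The classical parity argument on a path \cite{Linial} shows that the factor $1/\eps$ is necessary.

\begin{proposition}\label{pr:lower}
Let $\eps\le1/8$. Suppose that a distributed algorithm returns, on every instance and with probability at least $2/3$, a feasible $x$ with $\one^\top x\ge(1-\eps)\OPT$. Then it needs at least $1/\eps-6$ rounds on some instance with $n,d\le1/\eps$, even if its messages are unbounded.
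\end{proposition}

Both statements are proved in Appendix~\ref{app:dist}.

\section{Conclusions}
Positive linear and semidefinite programs can be solved in $\Ot(1/\eps)$ parallel rounds with no dependence on the width. The averaging step permits long proximal steps, and trimming keeps those steps safe while using only constant-accuracy computations. Our lower bound applies only to the distributed model, so a general parallel algorithm might still do better. Our analysis also does not cover mixed packing and covering constraints, because it relies on the bound $\nabla_iF\ge-1$.

\appendix
\section{Technical lemmas}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{le:F}]
(a) Write $\lambda_{\max}(\A(x))=1+\mu v$. Scaling $x$ to a feasible point shows that $\one^\top x\le(1+\mu v)\OPT$. We also have $\tr Y(x)\ge e^v$. Maximizing over $v$ gives
\[
-F(x)\le\OPT+\mu(v\,\OPT-e^v)\le\OPT+\mu\,\OPT\ln\OPT\le(1+\eps)\OPT.
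\]
If $F(x)\le0$, the same two bounds give $e^v\le n(L/\eps+v)$. This inequality fails at $v=2L$, because $e^{2L}\ge Le^L\ge14nL/\eps$. The ratio $e^v/(L/\eps+v)$ increases on $v\ge0$. Hence $v<2L$, that is, $\mu v<2\eps$.

(b) Let $\lambda_j\ge0$ be the eigenvalues of $\A(x)$, and let $y_j:=e^{(\lambda_j-1)/\mu}$. Then
\[
F(x)-\ip{\nabla F(x),x}+(1-2\eps)\tr Y(x)=\sum_jy_j(\mu+1-2\eps-\lambda_j).
\]
Since $\mu\le\eps$, the terms with $\lambda_j\ge1-\eps$ are nonpositive. Each other term is at most $y_j\le e^{-L}\le\eps/n$.

(c) Let $D:=\A(z\circ\delta)$. We have $-\A(z)\preceq D\preceq\A(z)$, so $\|\theta D/\mu\|\le1$. Golden--Thompson and the bound $e^{-v}\le1-v+v^2$ on $[-1,1]$ give
\[
\mu\tr Y(x-\theta z\circ\delta)\le\mu\tr Y(x)-\theta\ip{D,Y(x)}+\frac{\theta^2}{\mu}\ip{D^2,Y(x)}.
\]
We bound $D^2$ as in the usual proof of Kadison's inequality. We have
\[
\begin{pmatrix}KI&D\\D&\A(z\circ\delta\circ\delta)\end{pmatrix}
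\succeq\sum_iz_i\begin{pmatrix}1&\delta_i\\\delta_i&\delta_i^2\end{pmatrix}\otimes A_i\succeq0.
\]
Taking the Schur complement yields $D^2\preceq K\A(z\circ\delta\circ\delta)$. Substitute this above, and add the change $\theta\sum_iz_i\delta_i$ of the linear part of $F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:scalar}]
Since $\xi\ge-1/2$, we have $|\delta|\le1$. Put $\bar\delta:=\E\delta$ and
\[
\rho:=\bar\xi-\bar\delta=\E\frac{\xi^2}{1+\xi}\ge0.
\]
We first show that $u\,\E\delta^2\le4\rho$. From $1+\xi\ge1/2$ we get $\E\delta^2\le2\rho$, which settles the case $u\le2$. If $u>2$, then $\rho\ge u-3/2\ge u/4$, and the claim follows from $\delta^2\le1$. The expectation in the lemma is therefore at most
\begin{equation}\label{eq:A1}
2\big[\rho-(1+\sigma^2)\bar\xi\bar\delta\big].
\end{equation}

Let $q:=1+\bar\xi+\sigma^2u>0$. The variance bound gives $\E[U(1+\xi)]\le uq$. By Cauchy--Schwarz, $u^2\le\E[U/(1+\xi)]\,\E[U(1+\xi)]$. Hence $\E[U/(1+\xi)]\ge u/q$, which also holds when $u=0$. Using $1+\xi=(1-\eta)+U$ and $1/(1+\xi)=1-\delta$, we obtain
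\[
1=(1-\eta)(1-\bar\delta)+\E\frac{U}{1+\xi}\ge(1-\eta)(1-\bar\delta)+\frac uq.
\]
This rearranges to $(1-\eta)q\bar\delta\ge u-\eta q=(1-\eta)\bar\xi-\eta\sigma^2u$. Thus $\bar\xi\le q\bar\delta+2\eta\sigma^2u$. Since $q-1=(1+\sigma^2)\bar\xi+\eta\sigma^2$, it follows that
\[
\rho\le(1+\sigma^2)\bar\xi\bar\delta+\eta\sigma^2\bar\delta+2\eta\sigma^2u.
\]
Finally $\bar\delta\le\bar\xi\le u$, so \eqref{eq:A1} is at most $6\eta\sigma^2u$.
\end{proof}

\section{Proofs of the results in Section~\ref{sec:alg}}

\subsection{Proof of Lemma~\ref{le:key}: The inner loop}\label{app:key}
\emph{Invariants.} Since $v_{t,i}\ge-1$ and $\eta_t\le1/(2m)$, we have $0<\hat z_{t+1}\le z_t/(1-\frac1{2m})$. Within an epoch, each coordinate thus grows by a factor of at most $(1-\frac1{2m})^{-m}\le2$. Each epoch starts with $\A(z)\preceq7I$, either by (T1) or because $\tr\A(z_0)\le1/2$. This proves the two matrix bounds in \eqref{eq:inv}.

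Let $\theta:=c\gamma$, so that $\theta\le6\gamma\le1$ and $w_0\ge\theta z_0$. If $w_t\ge\theta z_t$, then
\[
w_{t+1}=(1-\gamma)w_t+(\gamma-\theta)z_t+\theta\hat z_{t+1}
\ge\gamma(1-\theta)z_t+\theta\hat z_{t+1}\ge\theta z_{t+1}.
\]
This completes the proof of \eqref{eq:inv}. In particular, $x_t\ge0$.

\emph{One step.} Fix $t$, and drop this index from $x_t$, $z_t$, $\eta_t$ and $v_t$. Put
\[
a_i:=\ip{A_i,Y(x)},\qquad\widetilde Y:=\E_t\widehat Y_t,\qquad
\tilde a_i:=\ip{A_i,\widetilde Y},\qquad\delta_i:=\frac{\eta v_i}{1+\eta v_i}\in[-1,1].
\]
Then $\hat z_{t+1}=z-z\circ\delta$ and $w_{t+1}=x-\theta z\circ\delta$. By \eqref{eq:param}, we have $\theta\le\mu/14$ and $14\theta^2/\mu\le\gamma/4$. Lemma~\ref{le:F}(c) with $K=14$ gives
\begin{equation}\label{eq:B1}
F(w_{t+1})\le F(x)+\gamma\sum_iz_i\Big[-c(a_i-1)\delta_i+\tfrac14a_i\delta_i^2\Big].
\end{equation}
Convexity gives $F(x)\le F(w_t)+\ip{\nabla F(x),x-w_t}$. Multiply this by $1-\gamma$, add $\gamma F(x)$ to both sides, and use $(1-\gamma)(x-w_t)=\gamma(z-x)$. The result is
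\begin{equation}\label{eq:B2}
F(x)\le(1-\gamma)F(w_t)+\gamma\big[F(x)-\ip{\nabla F(x),x}\big]+\gamma\sum_iz_i(a_i-1).
\end{equation}
Define
\[
H_i(a):=(a-1)-\frac{\delta_i}{\eta}-c(a-1)\delta_i+\tfrac14a\delta_i^2.
\]
Combining \eqref{eq:B1}, \eqref{eq:B2} and Lemma~\ref{le:F}(b) yields
\begin{equation}\label{eq:B3}
\frac{F(w_{t+1})-(1-\gamma)F(w_t)}{\gamma}+\frac{\one^\top\hat z_{t+1}-\one^\top z}{\eta}
\le-(1-2\eps)\tr Y(x)+\eps+\sum_iz_iH_i(a_i).
\end{equation}

\emph{Bias.} Each $H_i$ is affine, with slope at most $1+c+\frac14\le8$ in absolute value. Assumption~\ref{as:est} gives
\[
\sum_iz_i|a_i-\tilde a_i|\le\nu\tr\A(z)\le14n\nu,\qquad|\tr Y(x)-\tr\widetilde Y|\le n\nu.
\]
We may therefore replace $a_i$ by $\tilde a_i$ and $Y(x)$ by $\widetilde Y$ in \eqref{eq:B3} at an additive cost of $113n\nu\le\eps$.

\emph{Noise.} Lemma~\ref{le:scalar} with $U=\eta\ip{A_i,\widehat Y_t}$ and $u=\eta\tilde a_i$ states that $\E_t[\eta H_i(\tilde a_i)]\le6\eta^2\sigma^2\tilde a_i$. Hence
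\[
\E_t\sum_iz_iH_i(\tilde a_i)\le6\eta\sigma^2\ip{\A(z),\widetilde Y}
\le\frac{42\sigma^2}{m}\tr\widetilde Y\le\eps\tr\widetilde Y.
\]
So the left side of \eqref{eq:B3} has conditional expectation at most $-(1-3\eps)\tr\widetilde Y+2\eps$. Multiplying by $\eta_t$ and using $(1-\gamma)\eta_t=\eta_{t-1}$ gives \eqref{eq:key}.\qed

\subsection{Proof of Lemma~\ref{le:trim}: Trimming}\label{app:trim}
Let $\varphi(z):=L^{-1}\ln\tr e^{L\A(z)}$. The quantity $L(\varphi(z)-\ip{\A(z),P(z)})$ is the entropy of the eigenvalues of $P(z)$, which is at most $\ln n\le L$. Hence
\begin{equation}\label{eq:phi}
0\le\lambda_{\max}(\A(z))\le\varphi(z)\le\ip{\A(z),P(z)}+1.
\end{equation}
When the procedure returns, \eqref{eq:rough} gives $\ip{\A(z),P(z)}\le6$. Together with \eqref{eq:phi}, this proves (T1).

Now consider a pass that does not return. The threshold exists because $\sum_iz_i\min\{p_i,\tau\}$ increases continuously in $\tau$ from $0$ to a value above $3$. Let $z^+$ be the new vector. Then
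\begin{equation}\label{eq:shrink}
z_i^+\ge z_ie^{-\beta p_i/\tau},\qquad
\frac\beta2z_i\min\{p_i/\tau,1\}\le z_i-z_i^+\le\beta z_i.
\end{equation}
The exponent $\beta p_i/\tau$ is the increase of $\ip{A_i,\Lambda}$ in this pass, so (T2) holds. Summing the lower bound on $z_i-z_i^+$ shows that the removed mass is at least $\frac\beta2\cdot\frac2\tau=\beta/\tau$. This equals the increase of $\tr\Lambda$, so (T3) holds.

It remains to count passes. Let $D:=\A(z-z^+)$, so that $0\preceq D\preceq\beta\A(z)\preceq I/L$. Golden--Thompson and the bound $e^{-v}\le1-v/2$ on $[0,1]$ give
\[
\varphi(z^+)-\varphi(z)\le\frac1L\ln\Big(1-\frac L2\ip{D,P(z)}\Big)\le-\frac12\ip{D,P(z)}.
\]
The indices with $p_i<\tau$ contribute at most $2$ to the sum $\sum_iz_ip_i>3$. By \eqref{eq:rough} and \eqref{eq:shrink},
\[
\ip{D,P(z)}\ge\frac12\sum_ip_i(z_i-z_i^+)\ge\frac\beta4\sum_{i:\,p_i\ge\tau}z_ip_i\ge\frac\beta4.
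\]
Each such pass thus lowers $\varphi$ by at least $\beta/8$. Since $\varphi\ge0$, every call terminates.

An inner iteration has $\hat z_{t+1}\le(1+2\eta_t)z_t$. So $\A(\hat z_{t+1})\preceq\A(z_t)+28\eta_tI$, and $\varphi$ rises by at most $28\eta_t$. We also have $\varphi(z_0)\le2$ and $\sum_t\eta_t\le\Gamma$. Counting the $S$ returning passes as well, the total is at most $S+(8/\beta)(2+28\Gamma)=O(L^2/\eps)$.\qed

\subsection{Proof of Theorem~\ref{th:main}: The duality gap}\label{app:main}
By \eqref{eq:param},
\[
(1-\gamma)^T\le\eps,\qquad\frac{\eta_{T-1}}{\gamma}=\Gamma,\qquad
\frac{\eta_{-1}}{\gamma}=(1-\gamma)^T\Gamma,\qquad
(1-\eps)\Gamma\le\sum_{t=0}^{T-1}\eta_t\le\Gamma.
\]

\emph{Dual feasibility.} Use $1/(1+\xi)\ge e^{-\xi}$ in each proximal step and (T2) in each trimming. This gives
\[
z_{T,i}\ge z_{0,i}\exp\Big(\sum_t\eta_t-\Gamma\ip{A_i,Z}\Big).
\]
By (T1), $z_{T,i}\tr A_i\le\tr\A(z_T)\le7n$. Hence $z_{T,i}/z_{0,i}\le14nd\le e^L$, and
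\[
\ip{A_i,Z}\ge1-\eps-L/\Gamma\ge1-2\eps.
\]
So $\bar Y$ is feasible, and $\tr\bar Y\ge\OPT$.

\emph{Expected gap.} By (T3),
\[
\sum_{t=0}^{T-1}\big(\one^\top\hat z_{t+1}-\one^\top z_t\big)\ge\one^\top z_T-\one^\top z_0+\sum_s\tr\Lambda_s.
\]
Sum \eqref{eq:key} over $t$, take expectations and divide by $\Gamma$. Since $z_T\ge0$ and $\tr\Lambda_s\ge0$, we get
\[
\E\big[F(w_T)+(1-3\eps)\tr Z\big]\le(1-\gamma)^TF(w_0)+\frac{\one^\top z_0}{\Gamma}+2\eps.
\]
Here $F(w_0)\le\mu ne^{-1/(2\mu)}\le1$, $\one^\top z_0\le1$ and $1/\Gamma\le\eps$. This proves \eqref{eq:gap}.

\emph{The output.} Let $\Delta:=F(w_T)+(1-3\eps)\tr Z$. We have
\[
(1-3\eps)\tr Z\ge(1-5\eps)\tr\bar Y\ge(1-5\eps)\OPT.
\]
By Lemma~\ref{le:F}(a), the variable $\Delta+6\eps\OPT$ is therefore nonnegative. By \eqref{eq:gap}, its mean is at most $10\eps\OPT$. Markov's inequality shows that $\Delta\le94\eps\OPT$ with probability at least $9/10$. On this event,
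\[
\one^\top w_T\ge-F(w_T)\ge(1-5\eps)\tr\bar Y-94\eps\OPT\ge(1-99\eps)\tr\bar Y\ge0.
\]
In particular $F(w_T)\le0$, so $\bar x$ is feasible by Lemma~\ref{le:F}(a). Dividing by $1+2\eps$ gives $\one^\top\bar x\ge(1-101\eps)\tr\bar Y$.\qed

\subsection{Proof of Theorem~\ref{th:sketch}: Sketched exponentials}\label{app:sketch}
Replace $\eps$ by $\eps/101$. Take $\sigma^2=2/b$ and $m=\lceil84/(b\eps)\rceil$. We use the following result \cite[Theorem 4.1]{SV}. For every $J>0$ and $\zeta\in(0,1]$, there is an explicit polynomial of degree $O\big(\sqrt{\max\{J,\ln(1/\zeta)\}\ln(1/\zeta)}\big)$ that is within $\zeta$ of $e^{-v}$ on $[0,J]$.

\emph{Inner iterations.} Put $Q:=1+160n/(\gamma\eps^2)$, so that $\ln Q=O(L)$. For $\lambda\in[0,1+\mu\ln Q]$, we can write
\[
e^{(\lambda-1)/(2\mu)}=\sqrt Q\,e^{-v},\qquad\text{where }\ 0\le v:=\frac{1+\mu\ln Q-\lambda}{2\mu}\le O(L/\eps).
\]
The quoted result with $\zeta=\nu/(3Q)$ gives a polynomial $\pi$ of degree $O(L/\sqrt\eps)$ with $|\pi(\lambda)^2-e^{(\lambda-1)/\mu}|\le\nu$ on this interval. We use \eqref{eq:sketch} with $B=\pi(\A(x_t))$. Assumption~\ref{as:est} then holds whenever $\|Y(x_t)\|\le Q$.

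\emph{Trimming.} Let $\pi_0$ be the Taylor polynomial of $e^v$ of degree $k=\lceil140L\rceil$. For $v\ge0$, the number $e^{-v}\pi_0(v)$ is the probability that a Poisson variable of mean $v$ is at most $k$. By Markov's inequality, it lies in $[0.95,1]$ when $v\le7L$. So $B_0:=\pi_0(L\A(z)/2)$ satisfies $0.9\,e^{L\A(z)}\preceq B_0^2\preceq e^{L\A(z)}$.

Let $W:=B_0GG^\top B_0/b_0$, where $G$ has $b_0$ fresh Gaussian columns, and set $\widehat P:=W/\tr W$. Each of the numbers $\tr W$ and $\ip{A_i,W}$, divided by its mean, is a convex combination of variables distributed as $\chi^2_{b_0}/b_0$. By Jensen's inequality, its moment generating function is at most that of $\chi^2_{b_0}/b_0$. The Chernoff bound shows that all $d+1$ ratios lie in $[0.9,1.1]$, except with probability $2(d+1)e^{-\Omega(b_0)}$. In that case \eqref{eq:rough} holds.

\emph{Success probability.} For the analysis, define a reference run that uses the same randomness and makes two substitutions. It takes $B=Y(x_t)^{1/2}$ whenever $\|Y(x_t)\|>Q$. It takes $\widehat P=P(z)$ whenever \eqref{eq:rough} fails. Theorem~\ref{th:main} and Lemma~\ref{le:trim} apply to this run. It makes $O(L^2/\eps)$ trimming passes, so for a suitable $b_0=O(L)$ the second substitution occurs with probability at most $1/10$.

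For the first substitution, \eqref{eq:gap} and Lemma~\ref{le:F}(a) give $\E\tr Z\le2n$. Writing $\widetilde Y_t:=\E_t\widehat Y_t$, we get $\E\sum_t\eta_t\tr\widetilde Y_t\le2n\Gamma$. Since $\gamma T\le\ln(1/\eps)+1$,
\[
\eta_t\ge\gamma\Gamma(1-\gamma)^T\ge\gamma\Gamma e^{-2\gamma T}\ge\gamma\Gamma\eps^2/8.
\]
Hence $\E\sum_t\tr\widetilde Y_t\le16n/(\gamma\eps^2)$. By Markov's inequality, with probability at least $9/10$ we have $\|Y(x_t)\|\le\tr\widetilde Y_t+\nu\le Q$ for all $t$.

With probability at least $7/10$, the reference run therefore succeeds and makes no substitution. On that event it coincides with the actual run. We stop the actual run if it exceeds the number of passes in Lemma~\ref{le:trim}.

\emph{Cost.} A product of $\A(x)$ with a vector takes $O(N)$ work and $O(\log N)$ depth. So does the evaluation of $y^\top A_iy$ for all $i$ at one vector $y$. The inner iterations use $Smb=\Ot(\eps^{-2})$ sketch vectors, and each needs $O(L/\sqrt\eps)$ products. The $b$ vectors of an iteration are processed in parallel. Trimming uses $O(L^3/\eps)$ vectors, and each needs $O(L)$ products. These counts give the stated work and depth, and $Z$ is a nonnegative combination of the outer products of these vectors.\qed

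\section{Proofs of the results in Section~\ref{sec:dist}}\label{app:dist}

\begin{proof}[Proof of Theorem~\ref{th:dist}]
Let $z^{\mathrm{in}}$ be the input of \eqref{eq:local}, so that $Mz^{\mathrm{in}}\le14\cdot\one$. Property (T2) follows from $1/(1+\xi)\ge e^{-\xi}$. The vector $z$ only decreases. Hence the sets $V_r$ are nested, and $k_{r,i}$ is nonincreasing in $r$. We define $h_R$, $V_R$ and $k_{R,i}$ by the same formulas, using the final vector.

Call $i$ \emph{heavy} at step $r$ if $h_rk_{r,i}>2$, and \emph{light} otherwise. Since $k_{r,i}\le n/\eps$, no index is heavy when $r\le2$. If $i$ is heavy at step $r$, then the three previous steps divided $z_i$ by at least $2\cdot\frac32\cdot\frac54=\frac{15}4$. The heavy indices thus contribute at most $14\cdot\frac4{15}<4$ to any constraint. At the start of step $r$, we therefore have
\begin{equation}\label{eq:light}
\sum_{i\text{ light}}M_{ji}z_i>3\qquad\text{for every }j\in V_r.
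\end{equation}
The mass removed in step $r$ is at least
\[
\sum_{i\text{ light}}\frac{h_rk_{r,i}z_i}{3}=\frac{h_r}3\sum_{j\in V_r}\sum_{i\text{ light}}M_{ji}z_i\ge h_r|V_r|.
\]
This proves (T3).

For (T1), suppose that $j\in V_R$. Every light $i$ has $M_{ji}\le2/h_R\le1/(5n)$. All column sums are at least one, so $\one^\top z\le14n$. The left side of \eqref{eq:light} is then at most $14/5<3$, a contradiction. Hence $V_R$ is empty and (T1) holds.

For a general instance, replace $\eps$ by $\eps/102$. Each variable whose column sum exceeds $n/\eps$ outputs zero and withdraws. Run Algorithm~\ref{alg:main} on the remaining columns with exact gradients, $m=1$ and the trimming \eqref{eq:local}. The analysis uses $d$ only as an upper bound on the number of columns, so Theorem~\ref{th:main} applies.

Finally, add $\eps/n$ to every dual coordinate. This covers the withdrawn columns and increases the dual value by $\eps\le\eps\tr\bar Y$. The result is a $102\eps$-solution of the original instance. An inner iteration or a step of \eqref{eq:local} takes two communication rounds, so the total is $O(SR)$.
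\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
Let $q:=\lceil1/(2\eps)\rceil-2$, so that $q\ge2$ and $\eps(q+1)<1/2$. Take $2q+1$ variables and the constraints $x_i+x_{i+1}\le1$ for $1\le i\le2q$. Then $\OPT=q+1$.

For odd $i$, the other variables split into $q$ adjacent pairs, so $\one^\top x\le q+x_i$. A feasible $x$ of value at least $(1-\eps)(q+1)$ therefore has $x_i>1/2$ at every odd position. It follows that $x_i<1/2$ at every even position.

Form a second instance by detaching the last variable with its constraint and attaching them to the front of the path. The variable originally at position $q+1$ now has a position of the opposite parity. Every node whose local data changed is at distance at least $2q-2$ from it. After fewer than $2q-2$ rounds, its output has the same distribution in both instances. It cannot be above $1/2$ with probability $2/3$ in one instance and below $1/2$ with probability $2/3$ in the other. So at least $2q-2\ge1/\eps-6$ rounds are needed.
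\end{proof}

\end{document}
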